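\documentclass[a4paper,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\T}{\mathbf{T}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\radem}{\mathbf{r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\LPR}[1]{\mathit{LPR}_{#1}}
\newcommand{\LPRs}[1]{\mathit{LPR}_{#1}^{\mathrm{sep}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[The Littlewood--Paley--Rubio de Francia property]
{The Littlewood--Paley--Rubio de Francia property\\
for intervals of arbitrary lengths}
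\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and results}

Throughout, $X$ is a complex Banach space with norm $|\cdot|_X$, and $\G$ is either the circle $\T=\R/\Z$ or the line $\R$. We write $e_\xi(t)=e^{2\pi i\xi t}$, and $S_I$ denotes the Fourier projection onto an interval $I$ of frequencies. Let $\radem_j$ be independent Rademacher variables and $\gamma_j$ independent standard complex Gaussian variables. For $X=\C$ and $2\le p<\infty$, a theorem of J.~L.~Rubio de Francia \cite{RdF} asserts that
\begin{equation}\label{eq:LPR}
 \Big\|\Exp\Big|\sum_j\radem_jS_{I_j}f\Big|_X\Big\|_{L^p(\G)}
 \le C\|f\|_{L^p_X(\G)}
\end{equation}
for all finite families of disjoint intervals. Following E.~Berkson, T.~A.~Gillespie and J.~L.~Torrea \cite{BGT}, a space $X$ for which this remains true is said to have $\LPR p$. The choice of $\G$ is immaterial \cite{GT}.

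T.~Hyt\"onen, J.~L.~Torrea and D.~Yakubovich \cite{HTY} proved that \eqref{eq:LPR} holds for intervals of \emph{equal} length exactly when $X$ is a UMD space of type $2$, whatever the value of $p\in[2,\infty)$. For arbitrary lengths, two problems were left: to describe the property by the geometry of $X$, and to decide whether it depends on $p$. D.~Potapov, F.~Sukochev and Q.~Xu \cite{PSX} showed that $\LPR p$ passes to larger exponents, and that it holds for all $p>2$ in Banach lattices whose $2$-concavification is UMD; see also \cite{ALV}. The passage to smaller exponents remained open. As noted in \cite{DLV}, the known examples all come from function spaces. We refer to \cite{CH} for a recent account, including the question for Schatten classes.

In this paper we solve both problems, in the range $2<p<\infty$, for all spaces with G.~Pisier's property $(\alpha)$. For well-distributed intervals of arbitrary lengths, we solve them for every Banach space. We also prove \eqref{eq:LPR} for $n\times n$ matrices with a polylogarithmic constant, and so obtain a space with $\LPR p$ which embeds in no Banach lattice of finite cotype.

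The geometric condition is the following. By a \emph{form} on $X$ we mean the square of a Hilbertian seminorm. We say that $X$ has \emph{online type $2$} if there are a constant $C$ and a rule which assigns to every finite sequence $(x_1,\dots,x_k)$ in $X$ a form $q_k=q[x_1,\dots,x_k]$, in such a way that along every sequence
\begin{equation}\label{eq:mono}
 q_1\le q_2\le\dots\le q_n\le|\cdot|_X^2
\end{equation}
and
\begin{equation}\label{eq:online}
 \Exp\Big|\sum_{k=1}^n\gamma_kx_k\Big|_X\ge C
 \quad\Longrightarrow\quad\sum_{k=1}^nq_k(x_k)\ge1.
\end{equation}
By homogeneity this implies type $2$. If the forms could depend on the whole sequence, it would be the dual formulation of type $2$ which underlies the theorems of Kwapie\'n and Maurey. The point is that $q_k$ must be chosen before $x_{k+1}$ is seen, and cannot be decreased afterwards. In $L^s$, $2\le s<\infty$, the natural rule is
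\[
 q_k(x)=c\int\Big(\sum_{l\le k}|x_l|^2\Big)^{s/2-1}|x|^2,
\]
normalized and frozen once the square function becomes large. Monotone gradients play a similar role in online optimization \cite{KMS}. We shall see in Section~\ref{sec:suff} that the condition is strictly stronger than type $2$.

We identify an interval $\{a,\dots,b\}\subset\Z$ with $(a-\frac12,b+\frac12)\subset\R$, and let $2I$ be the open concentric double of $I$. A family $\{I_j\}$ is \emph{separated} if the intervals $2I_j$ are disjoint. A family is well distributed, in the sense of \cite{RdF}, if $\sum_j1_{2I_j}\le\kappa$ for a fixed integer $\kappa$; it then splits into $\kappa$ separated families. We use three variants of \eqref{eq:LPR}. In $\LPR p(\G,w)$, both norms are taken with respect to a weight $w$. In \emph{weak} $\LPR2(\G)$, the norms on the left and on the right are those of $L^{2,\infty}$ and $L^2_X$. In $\LPR{\infty,1}(\T)$, they are those of $L^1$ and $L^\infty_X$. The superscript ``sep'' means that the estimate is required only for separated families.

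\begin{theorem}\label{thm:sep}{\bf (Separated intervals.)}
For any Banach space $X$, and for $\G=\T$ or $\R$, the following are equivalent:
\begin{itemize}
\item $X$ is a UMD space with online type $2$,
\item $X$ has $\LPRs p(\G,w)$ for all $p\in(2,\infty)$ and all $w\in A_{p/2}$,
\item $X$ has $\LPRs p(\G)$ for some $p\in(2,\infty)$,
\item $X$ has weak $\LPRs2(\G)$,
\item $X$ has $\LPRs{\infty,1}(\T)$.
\end{itemize}
\end{theorem}

Recall that $X$ has property $(\alpha)$ if
\[
 \Exp\Big|\sum_{j,k}\radem_j\radem'_kx_{jk}\Big|_X
 \eqsim\Exp\Big|\sum_{j,k}\radem_{jk}x_{jk}\Big|_X,
\]
where all the signs are independent. Every subspace of a Banach lattice of finite cotype has this property \cite{Pisier}.

\begin{theorem}\label{thm:arb}{\bf (Arbitrary intervals.)}
If $X$ has property $(\alpha)$, the equivalences of Theorem~\ref{thm:sep} hold with the superscript ``sep'' removed. In particular, for each $p\in(2,\infty)$, such a space has $\LPR p$ if and only if it is a UMD space with online type $2$.
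\end{theorem}

Property $(\alpha)$ is not itself a consequence of $\LPR p$. Let $\mathcal S_q^n$ be the space of $n\times n$ matrices with the Schatten $q$-norm.

\begin{theorem}\label{thm:mat}{\bf (Matrices.)}
For $2<p<\infty$ and $2\le q\le\infty$, the $\LPR p(\R)$ constant of $\mathcal S_q^n$ is at most $C_p(\log 2n)^{5(1-2/q)}$. Consequently, there is a Banach space which has $\LPR p$ for all $p\in(2,\infty)$ and fails property $(\alpha)$.
\end{theorem}

Thus online type $2$ is necessary for $\LPR p$ in every Banach space. We do not decide whether $\LPR p$, for non-separated families, is independent of $p$ in spaces without property $(\alpha)$.

Each of the estimates on $\T$ listed above contains the corresponding $L^\infty$--$L^1$ estimate. So does each of those on $\R$. Indeed, fix a Schwartz function $\phi$ with spectrum in $(-\frac12,\frac12)$ and $|\phi|\ge1$ on $[0,1]$. Then $S_I(\phi f)=\phi S_If$ for trigonometric polynomials $f$, and Fej\'er means take care of general bounded $f$. Hence two implications remain for Theorem~\ref{thm:sep}; they occupy Sections~\ref{sec:nec} and~\ref{sec:suff}. The first is the harder one, and rests on Lemma~\ref{lem:key}, which produces functions with disjoint spectra and a prescribed pointwise Gram matrix. Theorems~\ref{thm:arb} and~\ref{thm:mat} are proved in Sections~\ref{sec:arb} and~\ref{sec:mat}.

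In the proofs, vectors will lie in a finite-dimensional subspace $X_0\subset X$, identified with a space of columns. For a positive matrix $Q=\sum_jx_jx_j^*$ and a form $q$ we put
\[
 \gamma(Q):=\Exp\Big|\sum_j\gamma_jx_j\Big|_X,\qquad q(Q):=\sum_jq(x_j).
\]
Both quantities depend only on $Q$, and both are increasing and uniformly continuous in $Q$. Conditional expectations for a filtration $(\mathcal F_k)$ are written $\Exp_k$. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ the Hilbert--Schmidt norm.

\section{The necessity of UMD and online type $2$}\label{sec:nec}

Assume that $X$ has $\LPRs{\infty,1}(\T)$. Disjoint intervals of equal length form two separated families, so $X$ is UMD by \cite[Theorem 1.1]{HTY}. It therefore has finite cotype, and we may replace the $\radem_j$ by $\gamma_j$ in the hypothesis \cite[12.27]{DJT}.

We first pass to the group $\F^N$, with its uniform probability and its characters $w_\xi(x)=(-1)^{\xi\cdot x}$. A \emph{block} is a set of frequencies $B=\F^k\times\{\eta\}$, where $0\le k\le N$ and $\eta\in\F^{N-k}$. Let $W_B$ be the corresponding Fourier projection.

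\begin{lemma}\label{lem:blocks}
There is a constant $K$ such that, for every $f:\F^N\to X$ and every family $\mathcal P$ of disjoint blocks,
\[
 \Exp\,\gamma\Big(\sum_{B\in\mathcal P}(W_Bf)(W_Bf)^*\Big)\le K\|f\|_\infty.
\]
\end{lemma}

\begin{proof}
Put $F(t)=f(\lfloor2t_1\rfloor,\dots,\lfloor2t_N\rfloor)$ on $\T^N$. For $\nu\in\Z^{N-k}$, let $F_\nu(t_1,\dots,t_k)$ be the Fourier coefficient in the last $N-k$ variables. The function $(-1)^{\lfloor2t\rfloor}$ has norm one in $L^2$ and only odd frequencies. Hence, for $B=\F^k\times\{\eta\}$, the lift of $(W_Bf)(W_Bf)^*$ equals $\sum_{\nu\equiv\eta\ (\mathrm{mod}\ 2)}F_\nu F_\nu^*$. The sets $\Z^k\times\{\nu\}$ arising from $\mathcal P$ are disjoint. By monotone convergence and Fej\'er approximation, it suffices to prove $\int\gamma(\sum_\nu F_\nu F_\nu^*)\le K\|F\|_\infty$ for finitely many such sets and a trigonometric polynomial $F$.

Let $R\ge1$ bound the coordinates of all frequencies involved, and let $L$ be a large integer. The map $n\mapsto\sum_jn_jL^j$ sends $[-R,R]^k\times\{\nu\}$ into the interval $I_\nu$ with centre $\sum_{j>k}\nu_jL^j$ and radius $2RL^k$. It sends all other lattice points of $[-R,R]^N$ to distance at least $L^{k+1}/2$ from this centre. So the $I_\nu$ are separated. Apply the hypothesis to $s\mapsto F(t_1+Ls,\dots,t_N+L^Ns)$, and integrate over $t\in\T^N$.
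\end{proof}

The supply of test functions comes from the next lemma, which does not involve $X$.

\begin{lemma}\label{lem:key}
Let $H$ be a Hermitian $m\times m$ matrix with $\|H\|\le1$, and let $\eps>0$. On some $\F^N$ there are a function $\pi$ with values $\pm1$ and mean zero, and matrix functions $V,\tilde V$ of the same size with $m$ columns, such that
\begin{itemize}
\item[(i)] $V(y)^*V(y)=I+\pi(y)H$ for every $y$;
\item[(ii)] the columns of $\tilde V$ have $L^2$ norm one and pairwise disjoint spectra;
\item[(iii)] $\Exp\|V-\tilde V\|_2^2<\eps$.
\end{itemize}
\end{lemma}

We need two facts about the group $\Gamma$ generated by involutions $a,b_1,\dots,b_m$, subject only to the further relation that the $b_j$ commute with each other. The first is a relative of the theorem of A.~Lubotzky and Y.~Shalom \cite{LS} that representations of free groups can be approximated by finite ones. Here we need $2$-groups.

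\begin{lemma}\label{lem:cover}
Let $\rho:\Gamma\to U(m)$ be a representation and $\eps>0$. There are a finite set $\Lambda$, on which $\Gamma$ acts transitively through a finite $2$-group, and maps $g,\tilde g:\Lambda\to U(m)$ with
\[
 g(a\lambda)=\rho(a)g(\lambda),\qquad
 \tilde g(b_j\lambda)=\rho(b_j)\tilde g(\lambda),\qquad
 \Exp_\lambda\|g(\lambda)-\tilde g(\lambda)\|_2^2<\eps.
\]
\end{lemma}

\begin{proof}
The two identities hold on $\Lambda=\langle a\rangle\times\langle b_1,\dots,b_m\rangle$, with $g$ and $\tilde g$ given by $\rho$ of the first and second coordinate. We improve this choice step by step. Fix $\delta>0$ and a finite $\delta$-net $\mathcal N$ of $U(m)$ consisting of matrices whose orders are powers of $2$. Put $h=g^{-1}\tilde g$, and call $\lambda$ bad if $\|h(\lambda)-I\|_2>\delta$. For some $u\in\mathcal N$, the set $E$ of bad points with $\|h(\lambda)-u\|_2\le\delta$ contains at least the fraction $1/|\mathcal N|$ of all bad points.

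Let $r$ be the order of $u$. On $\Lambda\times\Z/r\Z$ define
\begin{align*}
 a(\lambda,n)&=(a\lambda,\,n+1_E(\lambda)-1_E(a\lambda)),
 &g'(\lambda,n)&=g(\lambda)u^{n+1_E(\lambda)},\\
 b_j(\lambda,n)&=(b_j\lambda,n),
 &\tilde g'(\lambda,n)&=\tilde g(\lambda)u^n.
\end{align*}
This is an action of $\Gamma$ through a wreath product of $2$-groups. The identities persist, since $n+1_E(\lambda)$ is invariant under $a$. Moreover $h'=u^{-n}(u^{-1_E}h)u^n$, so $(\lambda,n)$ is bad only if $\lambda$ is bad and $\lambda\notin E$. The proportion of bad points has thus been multiplied by at most $1-1/|\mathcal N|$. Take $\delta^2<\eps/2$ and iterate until the mean square error is below $\eps$. Then restrict to an orbit on which it is smallest.
\end{proof}

The second fact says that every finite $2$-group quotient of $\Gamma$ is detected by an action by shears. We use rooted trees as coordinates, as in J.~Butcher's theory of integration methods \cite{Butcher}. The construction was suggested by the order conditions for splitting separable Hamiltonians; cf.~\cite{McL}.

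\begin{lemma}\label{lem:trees}
Let $\Gamma\to\Gamma_0$ be a homomorphism onto a finite $2$-group. There are finite-dimensional $\F$-spaces $Y,Z$ and maps $\phi:Z\to Y\setminus\{0\}$, $\psi_j:Y\to Z$ such that the action
\[
 a(y,z)=(y+\phi(z),z),\qquad b_j(y,z)=(y,z+\psi_j(y))
\]
has the following properties:
\begin{itemize}
\item[(i)] an element of $\Gamma$ which fixes some point is trivial in $\Gamma_0$;
\item[(ii)] if $(y,z)$ and $(y',z)$ are in the same orbit, then $y'=y$ or $y'=y+\phi(z)$.
\end{itemize}
\end{lemma}

\begin{proof}
The augmentation ideal of $\F[\Gamma_0]$ is nilpotent; choose $s\ge1$ so that its $(s+1)$-st power vanishes. Consider the rooted trees with at most $s$ vertices, labelled by the generators so that every edge joins an $a$ to some $b_j$. The \emph{branches} of a tree are the rooted trees left when its root is deleted. Introduce a coordinate $u_t\in\F$ for each isomorphism class $t$. The coordinates with root $a$ form $Y$, and the others form $Z$. A generator $c$ acts by
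\[
 u_t\longmapsto u_t+\prod_{t'\text{ a branch of }t}u_{t'}
 \qquad\text{if the root of $t$ is labelled $c$},
\]
and fixes the other coordinates. This action has the required shape. The coordinate of $\phi(z)$ at the one-vertex tree is $1$, so $\phi(z)\ne0$.

(i) Apply the letters of a word $c_1,\dots,c_L$ in this order. Let $N_t$ be the number of maps from the vertices of $t$ to $\{1,\dots,L\}$ which respect labels and put each child at an earlier position than its parent. The word changes $u_t$ by $N_t$ plus a linear combination of the $N_{t'}$, where the trees $t'$ are smaller and have the same root label, and the coefficients depend only on the initial point. This follows by induction on $t$: insert the corresponding expressions for the branches in the product above, expand, and sum over the occurrences of the root label. Consequently, if the word fixes a point, all $N_t$ are even.

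Write $c=1+\hat c$ in $\F[\Gamma_0]$. Then $\hat c^{\,2}=0$, and the $\hat b_j$ commute. Expand $\prod_i(1+\hat c_i)$ as a sum over subsets of positions. Apart from the empty set, a subset can contribute only if it has at most $s$ elements and a pattern
\[
 \beta_0\,\hat a\,\beta_1\,\hat a\cdots\hat a\,\beta_r,\qquad
 \beta_i=\prod_{j\in E_i}\hat b_j,\qquad E_1,\dots,E_{r-1}\neq\varnothing.
\]
Let $n_j(p)$ count the letters $b_j$ before position $p$. With $p_0=0$ and $p_{r+1}=L+1$, the number of subsets with this pattern is
\[
 \sum_{\substack{p_1<\dots<p_r\\c_{p_1}=\dots=c_{p_r}=a}}\
 \prod_{i=0}^r\prod_{j\in E_i}\big(n_j(p_{i+1})-n_j(p_i)\big).
\]
For $r=0$ this is a nonempty product of numbers $N_t$ for one-vertex trees. For $r\ge1$, keep one factor for each $0<i<r$; it counts the positions of some $b_j$ between $p_i$ and $p_{i+1}$. Expand all the other factors. Each resulting sum is an integer multiple of $N_t$, where $t$ is an alternating path with $2r-1$ vertices, rooted at its last vertex, with some leaves attached to its $a$-vertices. This tree has at most $s$ vertices. So every pattern occurs an even number of times, and $c_1\cdots c_L=1$ in $\Gamma_0$. The same holds for its inverse $c_L\cdots c_1$.

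(ii) After applying $a$ if necessary, $y$ and $y'$ agree at the one-vertex tree. Let $t$ be a larger tree with root $a$. Cut off a branch $t_2$, leaving $t_1$, and let $t'$ be obtained by attaching $t_1$ to the root of $t_2$ as a new branch. By the definition of the action, every generator preserves
\[
 u_t+u_{t'}+u_{t_1}u_{t_2}.
\]
Here $u_{t'}$ and $u_{t_2}$ are coordinates of $z$, and $t_1$ is smaller than $t$. Induction gives $y=y'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
A Hermitian contraction is the upper left corner of a Hermitian unitary matrix. Since columns can be discarded at the end, we may suppose that $H^2=I$. Define $\rho(a)=H$, and let $\rho(b_j)$ change the sign of the $j$-th coordinate. Apply Lemma~\ref{lem:cover}, and then Lemma~\ref{lem:trees} to the resulting $2$-group. By Lemma~\ref{lem:trees}(i), each orbit in $Y\times Z$ maps equivariantly onto $\Lambda$, and such a map preserves uniform probability. So we may regard $g$ and $\tilde g$ as functions on $Y\times Z$ with the same three properties.

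Let $O(y,z)$ be the orbit of $(y,z)$, and let the vectors $\delta_O$ be orthonormal. For $(\eta,z)\in Y\times Z$ put
\[
 V(\eta,z)=|Y|^{-1/2}\sum_{y\in Y}(-1)^{\eta\cdot y}\,\delta_{O(y,z)}\otimes g(y,z)^*,
\]
and define $\tilde V$ in the same way from $\tilde g$. Plancherel's theorem in $\eta$ gives (iii) and the normalization in (ii). By Lemma~\ref{lem:trees}(ii),
\[
 V^*V=\frac1{|Y|}\sum_{O(y',z)=O(y,z)}(-1)^{\eta\cdot(y+y')}g(y',z)g(y,z)^*
 =I+(-1)^{\eta\cdot\phi(z)}H.
\]
The sign has mean zero because $\phi(z)\ne0$, which proves (i).

The Fourier coefficient of $\tilde V$ at $(y,\zeta)$ is
\[
 A=|Y|^{-1/2}\,\Exp_z(-1)^{\zeta\cdot z}\,\delta_{O(y,z)}\otimes\tilde g(y,z)^*.
\]
Substituting $z+\psi_j(y)$ for $z$ gives $A=(-1)^{\zeta\cdot\psi_j(y)}A\rho(b_j)$. Thus the $l$-th column of $A$ vanishes unless $\zeta\cdot\psi_j(y)=\delta_{jl}$ for all $j$. This can happen for at most one $l$.
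\end{proof}

We can now prove a vector-valued version of A.~Garsia's lemma on increasing processes \cite{Garsia}.

\begin{lemma}\label{lem:garsia-nec}
Let $Q_0,\dots,Q_n$ be positive matrices adapted to the coordinate filtration of $\{\pm1\}^n$, and let $f:\{\pm1\}^n\to X_0$ satisfy
\begin{equation}\label{eq:carleson}
 \Exp_k\sum_{l\ge k}Q_l\le\Exp_k(ff^*),\qquad k=0,\dots,n.
\end{equation}
Then $\Exp\,\gamma(\sum_kQ_k)\le C_0K\|f\|_\infty$, with an absolute constant $C_0$.
\end{lemma}

\begin{proof}
A \emph{system} is a finite list of functions $g_i:\F^N\to X_0$, each with its own family $\mathcal P_i$ of disjoint blocks. We associate with it the matrix functions
\[
 \In=\sum_ig_ig_i^*,\qquad
 \Out=\sum_i\sum_{B\in\mathcal P_i}(W_Bg_i)(W_Bg_i)^*.
\]
Any positive matrix function can be added to both at once, by adjoining functions whose only block is $\F^N$. Put $A_k=\sum_{l\le k}Q_l$ and $F_k=\Exp_k(ff^*-\sum_{l>k}Q_l)$. Then $F_k\ge Q_k$ and $F_n=ff^*$. We claim that for all $k$ and $\delta>0$ there are a system and a measure-preserving map $\theta:\F^N\to\{\pm1\}^k$ with
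\begin{equation}\label{eq:claim}
 \In=F_k\circ\theta,\qquad\Exp\|\Out-A_k\circ\theta\|<\delta.
\end{equation}
For $k=0$, represent $F_0-Q_0$ by constant functions without blocks, and add $Q_0$.

Suppose that we have such a system at stage $k-1$. Since $\Exp_{k-1}(F_k-Q_k)=F_{k-1}$, we can write $F_k-Q_k=F_{k-1}+\omega_kD$. Here $\omega_k$ is the $k$-th coordinate, $D$ is $\mathcal F_{k-1}$-measurable, and $-F_{k-1}\le D\le F_{k-1}$. Let $R(x)$ be the matrix with columns $g_i(x)$. As $RR^*=F_{k-1}\circ\theta$, there are Hermitian contractions $H(x)$ with $RHR^*=D\circ\theta$.

The familiar absorption trick makes $H$ constant. Replace each $g_i$ by the functions $2^{-N/2}w_\xi g_i$, $\xi\in\F^N$, translating its blocks by $\xi$. This changes neither $\In$ nor $\Out$. It replaces $R(x)$ by $R(x)\otimes u_x^*$, where the vectors $u_x=2^{-N/2}(w_\xi(x))_\xi$ are orthonormal. Hence the single contraction $\sum_xH(x)\otimes u_xu_x^*$ serves for all $x$.

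Apply Lemma~\ref{lem:key} to this constant $H$, with new variables $y$ placed after $x$. The new functions are the columns of $R(x)V(y)^*$. To each of them we assign all the blocks $B\times\{\eta\}$, where $i$ is arbitrary, $B\in\mathcal P_i$, and $\eta$ is in the spectrum of the $i$-th column of $\tilde V$. These blocks are disjoint. With $\theta'(x,y)=(\theta(x),\pi(y))$, the new $\In$ is
\[
 RV^*VR^*=F_{k-1}\circ\theta+\pi\cdot D\circ\theta=(F_k-Q_k)\circ\theta'.
\]
If the functions were defined with $\tilde V$ in place of $V$, their projections onto $B\times\{\eta\}$ would be constant multiples of $w_\eta(y)W_Bg_i(x)$. For fixed $i$ and $B$, the squared moduli of these constants add up to one, so $\Out$ would be unchanged. By Bessel's inequality and Lemma~\ref{lem:key}(iii), the actual change of $\Out$ tends to zero in $L^1$ as $\eps\to0$. Adding $Q_k\circ\theta'$ to both matrices completes the induction.

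At stage $n$, the matrix $\In$ has rank at most one. Thus $g_i(x)=c_i(x)f(\theta(x))$ for $i=1,\dots,m$, with $\sum_i|c_i(x)|^2\le1$. By the dual form of Hin\v{c}in's inequality in $L^1$, there are functions $h_x$ on $\F^m$, bounded by $C_0$, whose Fourier coefficient at the $i$-th basis vector $\epsilon_i$ is $c_i(x)$. Lemma~\ref{lem:blocks}, applied to $h_x(y)f(\theta(x))$ and the blocks $B\times\{\epsilon_i\}$ with $B\in\mathcal P_i$, gives $\Exp\,\gamma(\Out)\le C_0K\|f\|_\infty$. Let $\delta\to0$ in \eqref{eq:claim}.
\end{proof}

It remains to extract a rule satisfying \eqref{eq:mono} and \eqref{eq:online}, which we do with $C=7C_0K$. The passage from a martingale inequality to a deterministic strategy by duality follows a known pattern; cf.~\cite{BN}.

Call a sequence \emph{minimal} if it satisfies the hypothesis of \eqref{eq:online} and none of its proper initial segments does. Fix a finite set $\Omega$ of minimal sequences and a finite-dimensional $X_0$ containing their terms. It suffices to find a rule on the initial segments of these sequences, with forms on $X_0$. Indeed, such a rule extends to all sequences by keeping the last form chosen, or zero if there is none. A pointwise limit along an ultrafilter, as $\Omega$ and $X_0$ increase, then gives a rule on $X$.

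Pad the sequences with zeros to a common length $n$, let $\mathcal F_k$ be generated by $x_1,\dots,x_k$, and put $Q_0=0$ and $Q_k=x_kx_k^*$. The adapted sequences $(q_k)$ satisfying \eqref{eq:mono} form a compact convex set. Suppose that none of them has $\sum_kq_k(Q_k)\ge1$ on all of $\Omega$. By the minimax theorem there is a probability on $\Omega$ for which
\begin{equation}\label{eq:minimax}
 \max_{(q_k)}\ \Exp\sum_kq_k(Q_k)<1.
\end{equation}
After a small perturbation, all its transition probabilities are positive dyadic rationals.

Let $\mathcal K$ be the convex hull of the random matrices $\Prob(\omega)^{-1}1_{\{\omega\}}yy^*$, where $\omega\in\Omega$ and $y$ is in the unit ball of $X_0$. It is compact. Let $\mathcal C$ be the closed convex set of adapted Hermitian sequences $(H_k)_{k=1}^n$ such that, for some $F\in\mathcal K$, we have $H_k\le\Exp_kF$ for all $k$. We claim that the sequence $R_k=\Exp_k\sum_{l\ge k}Q_l$ belongs to $\mathcal C$. Otherwise there are adapted real linear functionals $a_k$ with
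\[
 \Exp\sum_ka_k(H_k)\le1<\Exp\sum_ka_k(R_k)\qquad\text{for all }(H_k)\in\mathcal C.
\]
Since $\mathcal C$ contains all adapted negative sequences, each $a_k$ is a form. Testing on the generators of $\mathcal K$ shows that $q_k=a_1+\dots+a_k$ satisfies \eqref{eq:mono}. But $\Exp\sum_kq_k(Q_k)=\Exp\sum_ka_k(R_k)>1$, contrary to \eqref{eq:minimax}.

So $R_k\le\Exp_kF$, where $F=\sum_iy_iy_i^*$ is a finite sum and $s=\sum_i|y_i|_X^2$ has $\Exp s\le1$. Generate each step of the process by a fixed number of coin tosses, and put $Q=0$ at the intermediate times. The inequalities $R_k\le\Exp_kF$ persist, so we may assume that the filtration is dyadic. Let $\sigma$ be the first time at which $\Exp_ks>2$, or the final time if there is none. Then $\Exp_\sigma s\le4$, and $\sigma$ is the final time with probability at least $1/2$.

On each atom of $\mathcal F_\sigma$ we have $\Exp_\sigma F=\sum_iz_iz_i^*$, with $z_i\ne0$ and $\sum_i|z_i|_X^2\le4$. Using further tosses after the final time, let $f$ take the value $3z_i/|z_i|_X$ with a dyadic probability at least $|z_i|_X^2/9$, and the value zero otherwise. Then $f$ and the matrices $1_{\{k\le\sigma\}}Q_k$ satisfy \eqref{eq:carleson}. Since $\gamma(\sum_kQ_k)\ge C$ everywhere, Lemma~\ref{lem:garsia-nec} yields $C/2\le3C_0K$. This contradiction proves that $X$ has online type $2$.

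\section{Proof of the Littlewood--Paley estimate for separated intervals}\label{sec:suff}

Online type $2$ will be used only through the following converse of Lemma~\ref{lem:garsia-nec}. The measure $\Prob$ may be infinite, provided that it is $\sigma$-finite on $\mathcal F_0$.

\begin{lemma}\label{lem:garsia}
Let $X$ have online type $2$ with constant $C$. Let $Q_k=\sum_jx_{kj}x_{kj}^*$, $0\le k\le n$, be finite sums with $\mathcal F_k$-measurable vectors $x_{kj}\in X_0$. If \eqref{eq:carleson} holds for some $f\in L^2_{X_0}(\Prob)$, then
\[
 \Prob\Big(\gamma\Big(\sum_kQ_k\Big)>\lambda\Big)\le\frac{2C^2}{\lambda^2}\,\Exp|f|_X^2,\qquad\lambda>0.
\]
\end{lemma}

\begin{proof}
Since the rule need not be measurable, choose countably valued adapted $x'_{kj}$ with $\Exp\sum|x_{kj}-x'_{kj}|_X^2<\eps$. Apply the rule to the vectors $Cx'_{kj}/\lambda$, in lexicographic order, and let $q_k$ be the form reached after the $k$-th group, with $q_{-1}=0$. Where $\gamma(\sum x'_{kj}x'^{\,*}_{kj})\ge\lambda$, we have $\sum_{k,j}q_k(x'_{kj})\ge\lambda^2/C^2$. On the other hand,
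\[
 \Exp\sum_kq_k(Q_k)=\Exp\sum_k(q_k-q_{k-1})\Big(\Exp_k\sum_{l\ge k}Q_l\Big)
 \le\Exp\,q_n(f)\le\Exp|f|_X^2.
\]
Hence $\Exp\sum_{k,j}q_k(x'_{kj})\le2\Exp|f|_X^2+2\eps$. Apply Chebyshev's inequality and let $\eps\to0$.
\end{proof}

Type $2$ alone does not give this lemma. Take $X=\ell^2(\ell^4)$, the space used in \cite{NVW} for a related counterexample on stochastic convolutions. Denote its unit vectors by $v_{t,k}$, with outer index $t\in\F^n$ and inner index $k\le n$. For $x$ uniform in $\F^n$, with the coordinate filtration, put $f=\sum_k\radem_kv_{x,k}$ and $Q_k=\Exp_k(v_{x,k}v_{x,k}^*)$. Then \eqref{eq:carleson} holds and $|f|_X^2=\sqrt n$. At least $2^{n-k-1}$ points $t$ share exactly $k$ initial digits with $x$, and for each of them the coordinate $(t,k)$ has variance $2^{k-n}$. So $\gamma(\sum_kQ_k)^2\gtrsim n$, and this space does not have online type $2$.

Now let $X$ have online type $2$, and let $\{I_j\}$ be a finite separated family in $\R$, with centres $c_j$ and lengths $\ell_j$. For a Lipschitz function $m$ supported in $[-1,1]$, put
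\begin{equation}\label{eq:T}
 T_j^mf(x)=\int_\R m(\xi/\ell_j)\hat f(c_j+\xi)e_\xi(x)\ud\xi.
\end{equation}
If $z\notin\R$ and $f(t)=(t-z)g(t)$, integration by parts gives
\begin{equation}\label{eq:comm}
 T_j^mf(t)=(t-z)T_j^mg(t)+(2\pi i\ell_j)^{-1}T_j^{m'}g(t).
\end{equation}
This holds for $f\in L^2$. For smooth $m$ the operator has a Schwartz kernel, and it is enough that $g\in L^2$; this covers periodic $f$. Let $P_y$ be the Poisson kernel. For scalar $f$ and $z=x+iy$,
\begin{equation}\label{eq:poisson}
 P_y*|f|^2(x)=\frac y\pi\|g\|_{L^2}^2.
\end{equation}

\begin{lemma}\label{lem:bessel}
Let $U_j=T_j^{m_j}$, where the $m_j$ are supported in $[-1,1]$ and uniformly Lipschitz. For $X_0$-valued $f$ and $y>0$, we have pointwise
\[
 \sum_{\ell_j\ge1/y}P_y*\big[(U_jf)(U_jf)^*\big]
 +\sum_{1/y\le\ell_j<2/y}(U_jf)(U_jf)^*\le C\,P_y*(ff^*).
\]
\end{lemma}

\begin{proof}
By testing against functionals, we may take $f$ scalar. Fix $z=x+iy$. For $\ell_j\ge1/y$, formula \eqref{eq:comm} gives
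\[
 |U_jf(t)|\le|t-z|\big(|T_j^{m_j}g(t)|+|T_j^{m_j'}g(t)|\big).
\]
Each of the two functions in parentheses has squared $L^2$ norm at most $C\int_{2I_j}|\hat g|^2$, and squared supremum at most $C\ell_j\int_{2I_j}|\hat g|^2$. The $2I_j$ are disjoint, so at the point $x$ both sums are at most $Cy\|g\|_{L^2}^2$. Use \eqref{eq:poisson}.
\end{proof}

We bring in a filtration by the method of R.~Gundy and N.~Varopoulos \cite{GV}. Let $B_t$ be complex Brownian motion, started from Lebesgue measure on a horizontal line in the upper half-plane and stopped on $\R$. Let $Z_y$ be its real part when it first reaches height $y$. Each $Z_y$ is distributed according to Lebesgue measure. For $y'<y$, the increment $Z_{y'}-Z_y$ is independent of the past and has density $P_{y-y'}$. In particular,
\begin{equation}\label{eq:project}
 \Exp\big(u(Z_y)\mid Z_0\big)=P_y*u(Z_0).
\end{equation}

For $m\in C_c^\infty(-1,1)$, put $G^mf=\sum_j\gamma_jT_j^mf$. Its values are Gaussian sums, which we norm by $\|\cdot\|_\gamma=\Exp|\cdot|_X$. We write $M_2f=(M|f|_X^2)^{1/2}$, where $M$ is the Hardy--Littlewood maximal operator, and $u^\#$ for the sharp maximal function.

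\begin{lemma}\label{lem:smooth}
With constants independent of the separated family,
\[
 \big\|\,\|G^mf\|_\gamma\big\|_{L^{2,\infty}(\R)}\le C\|f\|_{L^2_X(\R)},
 \qquad\big(\|G^mf\|_\gamma\big)^\#\le CM_2f.
\]
\end{lemma}

\begin{proof}
We may take $f$ with values in $X_0$. For the first estimate, dilate so that all $\ell_j\ge1$, and start the Brownian motion at height $1$. Put $y_k=2^{-k}$, and let $\mathcal F_k$ be the past at the first visit to height $y_k$. Define $k(j)$ by $2^{k(j)}\le\ell_j<2^{k(j)+1}$, and let
\[
 m_j(\xi)=m(\xi)\exp\big(2\pi\ell_jy_{k(j)}|\xi|\big),\qquad U_j=T_j^{m_j}.
\]
The $m_j$ are uniformly Lipschitz, and $P_{y_{k(j)}}*U_jf=T_j^mf$. Set $x_j=U_jf(Z_{y_{k(j)}})$ and $Q_k=\sum_{k(j)=k}x_jx_j^*$. For $l>k$ we have $P_{y_k-y_l}\le2P_{y_k}$. So Lemma~\ref{lem:bessel} gives
\[
 \Exp_k\sum_{l\ge k}Q_l\le C\,P_{y_k}*(ff^*)(Z_{y_k})=C\,\Exp_k\big(f(Z_0)f(Z_0)^*\big).
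\]
By Lemma~\ref{lem:garsia}, the $L^{2,\infty}(\Prob)$ norm of $\|\sum_j\gamma_jx_j\|_\gamma$ is at most $C\|f\|_{L^2_X}$. By \eqref{eq:project}, the conditional expectation of this Gaussian sum given $Z_0$ is $G^mf(Z_0)$. Conditional expectations are bounded on $L^{2,\infty}$, so the first estimate follows.

For the second, let $J$ be an interval of length $y$ containing $x_0$. Put $g(t)=f(t)/(t-x_0-iy)$, so that $\|g\|_{L^2_X}\lesssim y^{-1/2}M_2f(x_0)$. Write $G^m=G_0^m+\sum_{k\ge1}G_k^m$, where $G_0^m$ contains the terms with $\ell_jy\ge1$ and $G_k^m$ those with $2^{-k}\le\ell_jy<2^{1-k}$. By \eqref{eq:comm} and the contraction principle,
\begin{equation}\label{eq:local}
 \|G_0^mf\|_\gamma\lesssim y\big(\|G_0^mg\|_\gamma+\|G_0^{m'}g\|_\gamma\big)\qquad\text{on }J.
\end{equation}
By the weak type estimate, the mean of $\|G_0^mf\|_\gamma$ over $J$ is therefore $\lesssim M_2f(x_0)$.

Next, $(T_j^mf)'=\ell_jT_j^{\tilde m}f$ with $\tilde m(\xi)=2\pi i\xi m(\xi)$. Lemma~\ref{lem:garsia}, with $n=0$ and trivial $\mathcal F_0$, shows that $Q\le\Exp(ff^*)$ implies $\gamma(Q)^2\lesssim\Exp|f|_X^2$ on any probability space. Combining this with Lemma~\ref{lem:bessel} at height $2^ky$, we get for $x\in J$ and $k\ge1$
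\[
 \|(G_k^mf)'(x)\|_\gamma\lesssim\frac{2^{-k}}y\big(P_{2^ky}*|f|_X^2(x)\big)^{1/2}
 \lesssim\frac{2^{-k}}yM_2f(x_0).
\]
So $\sum_{k\ge1}G_k^mf$ oscillates by at most $CM_2f(x_0)$ on $J$.
\end{proof}

Let $p>2$ and $w\in A_{p/2}$. The weighted Fefferman--Stein inequality and Muckenhoupt's theorem now give
\[
 \big\|\,\|G^mf\|_\gamma\big\|_{L^p(\R,w)}\le C\|f\|_{L^p_X(\R,w)},
\]
first for smooth compactly supported $f$ and then by density. For the circle, regard $f$ as a periodic function. Then $\|G^mf\|_\gamma$ is periodic and all $\ell_j\ge1$. So \eqref{eq:local} with $J=[0,1]$ gives the weak type estimate on $\T$, and bounds the mean of $\|G^mf\|_\gamma$ by $C\inf M_2f$. Together with the sharp function estimate, this gives the weighted bound on $\T$.

Finally, let $X$ also be UMD, and take $m=1$ on $[-\frac12,\frac12]$. Then $S_{I_j}f=S_{I_j}(e_{c_j}T_j^mf)$. The operator $\sum_j\radem_jg_j\mapsto\sum_j\radem_jS_{I_j}g_j$ is bounded on $L^p_{\Rad X}(\G,w)$ for $1<p<\infty$ and $w\in A_p$, where $\Rad X$ is the space of Rademacher sums. This is \cite[Lemma 3.1]{HTY}, whose proof by modulated Hilbert transforms applies on either group. By interpolation the operator is also bounded on $L^{2,\infty}_{\Rad X}(\G)$. Since Gaussian averages dominate Rademacher averages, Theorem~\ref{thm:sep} is proved.

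\section{Proof of Theorem~\ref{thm:arb}}\label{sec:arb}

Only sufficiency needs an argument. We use the Whitney decomposition of \cite{RdF}, as adapted to Rademacher sums in \cite[Section 2]{PSX}. Let $\mathcal L$ be $L^{2,\infty}(\G)$, or $L^p(\G,w)$ with $p>2$ and $w\in A_{p/2}$. Put $D_k=[2^k,2^{k+1})$; on the circle we take $k\ge0$ and add $D_{-1}=\{0\}$. If $Y$ is UMD and $F$ is a $Y$-valued function with spectrum in $[0,\infty)$, then
\begin{equation}\label{eq:reverse}
 \big\||F|_Y\big\|_{\mathcal L}\lesssim
 \Big\|\Exp\Big|\sum_k\radem_k'S_{D_k}F\Big|_Y\Big\|_{\mathcal L}.
\end{equation}
Indeed, $\sum_k\radem'_kF_k\mapsto\sum_kS_{D_k}F_k$ is bounded from $L^p_{\Rad Y}(w)$ to $L^p_Y(w)$ for $1<p<\infty$ and $w\in A_p$. This is the dual form of J.~Bourgain's dyadic Littlewood--Paley inequality \cite{Bourgain}; the weights are supplied by Calder\'on--Zygmund theory, cf.~\cite{FHL}. The weak case follows by interpolation.

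Cut each of the disjoint intervals into two halves. By reflection it is enough to treat the left halves $I_j^-$, with left endpoints $a_j$. Put $I_{jk}=I_j^-\cap(a_j+D_k)$. The doubles of these intervals have overlap bounded by an absolute constant, so the $I_{jk}$ form a bounded number of separated families. Apply \eqref{eq:reverse} with $Y=\Rad X$ and $F=\sum_j\radem_je_{-a_j}S_{I_j^-}f$. The contraction principle and property $(\alpha)$ give
\[
 \Big\|\Exp\Big|\sum_j\radem_jS_{I_j^-}f\Big|_X\Big\|_{\mathcal L}
 \lesssim\Big\|\Exp\Big|\sum_{j,k}\radem_j\radem_k'S_{I_{jk}}f\Big|_X\Big\|_{\mathcal L}
 \lesssim\Big\|\Exp\Big|\sum_{j,k}\radem_{jk}S_{I_{jk}}f\Big|_X\Big\|_{\mathcal L}.
\]
Theorem~\ref{thm:sep} bounds the last expression. On $\R$, one first keeps only $k\ge k_0$ and then lets $k_0\to-\infty$.

\section{Matrices, and $\LPR p$ without property $(\alpha)$}\label{sec:mat}

For a matrix $A$, write $|A|^2=A^*A$. We start with a dimensional version of Garsia's lemma.

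\begin{lemma}\label{lem:matgarsia}
Let $Q_1,\dots,Q_{2^s}$ be adapted positive $n\times n$ matrices with $\Exp_k\sum_{l\ge k}Q_l\le I$ for all $k$. Then $\Exp\|\sum_kQ_k\|\lesssim(s+1)^2\log2n$.
\end{lemma}

\begin{proof}
For a dyadic interval $J=(j,j']$ of indices, put $R_J=\Exp_j\sum_{k\in J}Q_k\le I$. Let $A_t=\sum_{|J|=2^t}R_J$ for $0\le t\le s$, and $A_{-1}=\sum_kQ_k$. Then $A_{t-1}=\sum_{|J|=2^t}R'_J$, where $R'_J$ is $\mathcal F_{j'}$-measurable, $0\le R'_J\le2I$, and $\Exp_jR'_J=R_J$. For $0<\eps\le1/2$, it follows that $\log\Exp_j\exp(\eps R'_J)\le(\eps+2\eps^2)R_J$.

Lieb's concavity theorem gives $\Exp\tr\exp(H+Y)\le\tr\exp(H+\log\Exp e^Y)$ for fixed Hermitian $H$ and random Hermitian $Y$ \cite[Corollary 3.3]{Tropp}. Using this conditionally, from the last interval to the first, we obtain
\[
 \Exp\tr\exp\big(\eps A_{t-1}-(\eps+2\eps^2)A_t\big)\le n.
\]
By Jensen's inequality, $\Exp\|A_{t-1}\|\le(1+2\eps)\Exp\|A_t\|+\eps^{-1}\log n$. Take $\eps=1/(2s+2)$ and iterate, starting from $A_s\le I$.
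\end{proof}

Let $B$ be a complex Brownian motion. We call a martingale $h$ the \emph{analytic part} of a martingale $g$ if
\[
 \mathrm dg=u\ud B+v\ud\bar B,\qquad\mathrm dh=u\ud B,\qquad h_0=0.
\]
For matrix martingales of any size and $r\ge2$,
\begin{equation}\label{eq:analytic}
 \|h_\infty\|_{L^r(\mathcal S_r)}\lesssim r^2\|g_\infty-g_0\|_{L^r(\mathcal S_r)}.
\end{equation}
Indeed, the $L^r$ UMD constant of $\mathcal S_r$ is $O(r)$ \cite{Ran}. Replacing the integrator $B$ by an independent copy $B'$, or conversely, costs at most this constant \cite{Garling}. In the decoupled integral, the part $\int u\ud B'$ is extracted contractively by averaging over rotations of $B'$.

\begin{lemma}\label{lem:mart}
Let $\zeta_1\le\dots\le\zeta_N$ be finite stopping times. For $1\le i\le N$, let $g^i$ be a bounded $n\times n$ matrix martingale which is constant after $\zeta_i$ and has analytic part $h^i$. Let $h$ be the $Nn\times n$ matrix with blocks $h^i$. Suppose that
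\begin{itemize}
\item[(a)] $\sum_{i>\theta}|g^i_t|^2\le I$ whenever $0\le\theta<N$ and $t<\zeta_{\theta+1}$;
\item[(b)] $\Exp_\tau|h_\infty-h_\tau|^2\le I$ for every stopping time $\tau$.
\end{itemize}
Then $\Prob\big(\|h_\infty\|>C_\delta(\log2n)^{9/2}\big)\le4\delta$ for every $\delta\in(0,1)$, where $C_\delta$ depends only on $\delta$.
\end{lemma}

\begin{proof}
We use a decomposition of Rademacher--Menshov type, in the clock given by the Hilbert--Schmidt quadratic variation $\langle h\rangle$. By (b), $\Exp\langle h\rangle_\infty=\Exp\|h_\infty\|_2^2\le n$. Let $L\ge2$ be the least integer with $M:=2^L\ge n/\delta$. Stop all processes when $\langle h\rangle_t$ or $\|h_t\|_2^2$ reaches $M$. This preserves (a) and (b), and changes $h_\infty$ with probability at most $2\delta$. For $0\le j\le M$ put
\[
 \tau_j=\inf\{t:\langle h\rangle_t\ge j\},\qquad k_j=\#\{i:\zeta_i<\tau_j\}.
\]
For $J=(j,j']$, write $\Delta_Jh=h_{\tau_{j'}}-h_{\tau_j}$, and abbreviate $\Delta_{(j-1,j]}$ to $\Delta_j$. Terms with indices out of range are zero.

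The indices $i$ which survive until $\tau_{j'}$ are not known at time $\tau_j$, so we prepare a short list of guesses. Put $S_j(\theta)=\sum_{i\le\theta}\|h^i_{\tau_j}\|_2^2\le M$. Starting from $\Theta_{-1}=\{N\}$, obtain $\Theta_j$ from $\Theta_{j-1}$ by adding $k_j$ and all $\theta$ for which $(S_j(\theta),S_j(\theta+1)]$ contains a multiple of $M^{-2}$. Then $\Theta_j$ is $\mathcal F_{\tau_j}$-measurable, it has $O(M^4)$ elements, and
\begin{equation}\label{eq:gap}
 \Theta_j\cap[\theta,i)=\varnothing\quad\Longrightarrow\quad S_j(i)-S_j(\theta)\le M^{-2}.
\end{equation}
For each dyadic $J=(j,j']\subset(0,M]$ define
\[
 \theta_J=\min\{\theta\in\Theta_j:\theta\ge k_{j'}\},\qquad
 Q_J=\sum_{i>\theta_J}|\Delta_Jh^i|^2.
\]
These are $\mathcal F_{\tau_{j'}}$-measurable. We claim that, pathwise,
\begin{equation}\label{eq:RM}
 |h_\infty|^2\lesssim L\Big(I+\sum_j|\Delta_jh|^2+\sum_JQ_J\Big).
\end{equation}
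For a given $i$, let $e$ be the largest $j$ with $k_j<i$, and let $b$ be the least $j$ for which $\Theta_j$ meets $[k_e,i)$. Since $k_e\in\Theta_e$, we have $b\le e$, and
\[
 h^i_\infty=h^i_{\tau_{b-1}}+\Delta_bh^i+\Delta_{(b,e]}h^i+\Delta_{e+1}h^i.
\]
By \eqref{eq:gap}, the indices $i$ with a given pair $(b,e)$ contribute at most $M^{-2}$ to $\sum_i\|h^i_{\tau_{b-1}}\|_2^2$. So this sum is at most $1$. The interval $(b,e]$ is a disjoint union of $O(L)$ dyadic intervals $J=(j,j']$. For each of them, $\Theta_j\supset\Theta_b$ and $k_{j'}\le k_e$, whence $\theta_J<i$. The Cauchy--Schwarz inequality now gives \eqref{eq:RM}.

Next we bound the individual terms. Fix $J=(j,j']$ and an integer $l$, and let $\theta$ be the $l$-th element of $\Theta_j\setminus\{N\}$, on the event where it exists. Consider the increments of $(g^i)_{i>\theta}$ over the time interval $(\tau_j,\tau_{j'}\wedge\zeta_{\theta+1}]$. They form a martingale, because $\theta$ is known at time $\tau_j$. By (a) and continuity, its operator norm is at most $2$, and it has rank at most $n$. By \eqref{eq:analytic} with $r=L$, the operator norm of its analytic part is $O(L^2)$ in $L^r$. When $\theta=\theta_J$, we have $\zeta_{\theta+1}\ge\tau_{j'}$, and this operator norm is $\|Q_J\|^{1/2}$.

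There are $O(M^5)$ pairs $(J,l)$, and $M^{1/r}=2$. Also $\|\Delta_jh\|_2$ is $O(L)$ in $L^r$, by Burkholder's inequality. Hence, with probability at least $1-\delta$, all the matrices $Q_J$ and $|\Delta_jh|^2$ have norm at most $\lambda=CL^4/\delta$.

Replace those of norm greater than $\lambda$ by zero. For the intervals $J$ of one fixed length, the resulting sequence $(Q_J)$ is adapted, and $Q_J\le|\Delta_Jh|^2$. By (b) and the orthogonality of increments, it satisfies the hypothesis of Lemma~\ref{lem:matgarsia} after division by $\lambda+1$. The same holds for the sequence $(|\Delta_jh|^2)$. Thus the truncated right side of \eqref{eq:RM} has expected norm $O(L\cdot L\cdot\lambda L^3)=O(L^9/\delta)$. Markov's inequality completes the proof.
\end{proof}

To apply this, let $I_j=(a_j,a_j+\ell_j)$ be disjoint intervals of $\R$, numbered so that $\ell_1\le\dots\le\ell_N$. Let $f$ be $n\times n$ matrix-valued with $\hat f\in C_c^\infty$. Put $\mu(\xi)=(1-|\xi|)_+e^{4\pi|\xi|}$. We use \eqref{eq:T} with $a_j$ in place of $c_j$, and set
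\[
 g^j=T_j^\mu f,\qquad h^j=S_{[0,\infty)}g^j.
\]
The same letters denote the Poisson extensions to the upper half-plane.

\begin{lemma}\label{lem:hyp}
For $z=x+iy$ with $y>0$,
\[
 \sum_{\ell_j\ge1/y}\Big(|g^j(z)|^2+P_y*|h^j-h^j(z)|^2(x)\Big)\le C\,P_y*|f|^2(x).
\]
\end{lemma}

\begin{proof}
Applying the matrices to a vector and summing over coordinates, we reduce to scalar $f$. Write $f(t)=(t-z)\phi(t)$. We have $g^j(z)=T_j^\kappa f(x)$ with $\kappa(\xi)=\mu(\xi)e^{-2\pi\ell_jy|\xi|}$. By \eqref{eq:comm} and the Cauchy--Schwarz inequality,
\[
 |g^j(z)|^2\lesssim\Big(y\int|\hat\phi(a_j+\xi)|e^{-2\pi y|\xi|}\ud\xi\Big)^2
 \lesssim y\int|\hat\phi(a_j+\xi)|^2e^{-2\pi y|\xi|}\ud\xi.
\]
The points $a_j$ in question are at least $1/y$ apart, so these terms add up to $O(y\|\phi\|_{L^2}^2)$.

For the other terms, let $S=S_{[0,\infty)}$. The function $(t-z)^{-1}$ has negative spectrum, and multiplication by it preserves negative spectrum. Hence, by \eqref{eq:comm},
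\[
 \frac{h^j-h^j(z)}{t-z}=S\Big(\frac{g^j}{t-z}\Big)
 =ST_j^\mu\phi+\frac1{2\pi i\ell_j}S\Big(\frac{ST_j^{\mu'}\phi}{t-z}\Big).
\]
For $\ell_j\ge1/y$, the squared $L^2$ norm of this is $\lesssim\int_{I_j}|\hat\phi|^2$. Sum over $j$ and use \eqref{eq:poisson}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mat}]
Start the Brownian motion of Section~\ref{sec:suff} at a height $y_0>1/\ell_1$, and let $\zeta_j$ be the first time at height $1/\ell_j$. Put
\[
 g^j_t=g^j(B_{t\wedge\zeta_j}),\qquad h^j_t=h^j(B_{t\wedge\zeta_j})-h^j(B_0).
\]
By It\^o's formula, $h^j_t$ is the analytic part of $g^j_t$. Let $F_t$ be the Poisson extension of $C\|f\|^2$, evaluated at $B_t$. If $t<\zeta_j$, then $\operatorname{Im}B_t>1/\ell_j$. So Lemma~\ref{lem:hyp} and optional stopping give conditions (a) and (b) of Lemma~\ref{lem:mart}, with $F_tI$ and $F_\tau I$ on the right.

The usual good-$\lambda$ argument now applies. Take $4\delta=2^{-p-1}$ and $A=2C_\delta(\log2n)^{9/2}$. Let $\tau$, $\tau'$ and $\sigma$ be the first times at which $\|h_t\|\ge\lambda$, $\|h_t\|\ge2\lambda$ and $F_t\ge(\lambda/A)^2$, respectively. Conditionally on $\{\tau<\sigma\}$, restart the processes at $\tau$, stop them at $\tau'\wedge\sigma$, and multiply them by $A/\lambda$. With $h^\star=\sup_t\|h_t\|$ and $F^\star=\sup_tF_t$, Lemma~\ref{lem:mart} gives
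\[
 \Prob\big(h^\star>2\lambda,\ A\sqrt{F^\star}<\lambda\big)\le2^{-p-1}\Prob(h^\star\ge\lambda).
\]
Here $h^\star\in L^p(\Prob)$ by Doob's inequality, since $h^j\in L^p(\R)$. Integrating, and using Doob's inequality in $L^{p/2}$ for $F$, we get $\|h^\star\|_p\lesssim_pA\|f\|_{L^p(\mathcal S_\infty^n)}$.

Take the conditional expectation of $h_\infty$ given the exit point, using \eqref{eq:project}, and let $y_0\to\infty$. The terms $h^j(B_0)$ tend to zero in $L^p$, and we obtain
\[
 \Big\|\Big(\sum_j|h^j(\cdot+2i/\ell_j)|^2\Big)^{1/2}\Big\|_{L^p(\mathcal S_\infty^n)}
 \lesssim_p(\log2n)^{9/2}\|f\|_{L^p(\mathcal S_\infty^n)}.
\]
Up to the factor $e_{-a_j}$, the function $h^j(\cdot+2i/\ell_j)$ is obtained from $f$ by the multiplier $1_{I_j}(\xi)\big(1-(\xi-a_j)/\ell_j\big)$. Reflection gives the same bound for the multipliers $1_{I_j}(\xi)(\xi-a_j)/\ell_j$. Adding the two, we get it for $(\sum_j|S_{I_j}f|^2)^{1/2}$, and transposition gives it for $(\sum_j|(S_{I_j}f)^*|^2)^{1/2}$. The matrix Hin\v{c}in inequality \cite[Section 4]{Tropp} bounds $\Exp\|\sum_j\radem_jS_{I_j}f\|$ by $C\sqrt{\log2n}$ times the larger of the norms of these two square functions. This proves the estimate for $q=\infty$. For $q=2$ it is the Hilbert space case of Rubio de Francia's theorem, and complex interpolation gives the remaining values of $q$.

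For $n\ge16$ define $q_n$ by $1-2/q_n=1/\log\log n$, and let $X$ be the $\ell^4$-sum of the spaces $\mathcal S_{q_n}^n$. The summands have uniformly bounded $\LPR4$ constants. So $X$ has $\LPR4$, by Kahane's inequality and Fubini's theorem, and it has $\LPR p$ for $p>4$ by \cite{PSX}.

For $2<p<4$, write $1/p=(1-\vartheta)/p_0+\vartheta/4$ with $p_0>2$ and $0<\vartheta<1$. Discarding finitely many summands, define $q_n'$ by $1-2/q_n'=(\vartheta\log\log n)^{-1}$. The $\ell^4$-sum of the $\mathcal S_{q_n'}^n$ has $\LPR4$ by the same argument. The $\ell^4$-sum of the $\mathcal S_2^n$ embeds in $L^4$, and so has $\LPR{p_0}$ by \cite{PSX}. Complex interpolation between these two sums shows that $X$ has $\LPR p$.

Finally, for the matrix units $E_{jk}$ of $\mathcal S_q^n$,
\[
 \Big\|\sum_{j,k}\radem_j\radem'_kE_{jk}\Big\|_{\mathcal S_q}=n,\qquad
 \Exp\Big\|\sum_{j,k}\radem_{jk}E_{jk}\Big\|_{\mathcal S_q}\lesssim n^{1/2+1/q}.
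\]
Since $n^{1/2-1/q_n}\to\infty$, the space $X$ fails property $(\alpha)$. In particular, it embeds in no Banach lattice of finite cotype.
\end{proof}

\end{document}
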